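\documentclass{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newcommand{\Ab}{\mathbb A}
\newcommand{\Fb}{\mathbb F}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Qb}{\mathbb Q}
\newcommand{\Vb}{\mathbb V}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\mcf}{\mathcal F}
\newcommand{\mcq}{\mathcal Q}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}[definition]{Question}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\title{Counting points on cubics and on intersections of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
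Let $X\subset\Pb^{n-1}$ be a cubic hypersurface over $\Qb$ with $n\ge10$. We prove Wooley's conjecture that $X$ has $\gg B^{n-9}$ rational points of height at most $B$, the only exception being a cone in $\Pb^9$ whose sole rational point is its vertex. This was known for non-conical $X$ with $n\ge 39$. We also show that the exponent lost in Schmidt's lower bound for the number of integer zeros of $r$ forms of odd degree is at most polynomial in $r$. Our method for cubics uses the polar cone of a general rational point, taken modulo squares of primes, to produce points of small height.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\Pb^{n-1}$ be a cubic hypersurface over $\Qb$, and let $N(X,B)$ be the number of its rational points of height at most $B$. The existence of a rational point has a long history. Heath-Brown \cite{HB07} showed that $n\geq14$ suffices, and Bonolis, Browning, Glas and Wang \cite{BBGW} recently reached $n\ge10$. Less is known about the number of points when nothing is assumed about the singularities of $X$.

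There are cubic forms in nine variables with no non-trivial rational zero, and a cone in $\Pb^{n-1}$ over one of them has $O(B^{n-9})$ points of height at most $B$. Wooley conjectured that nothing worse can happen (see \cite{KR}).

\begin{question}\label{q:wooley}
Does every cubic hypersurface $X\subset\Pb^{n-1}_\Qb$ with $n\ge10$ satisfy $N(X,B)\gg B^{n-9}$?
\end{question}

Kumaraswamy and Rome \cite{KR} gave a positive answer when $n\ge39$ and $X$ is not a cone. In this paper we settle all cases.

\begin{theorem}[Wooley's conjecture]\label{thm:cubic}
Let $X\subset\Pb^{n-1}_\Qb$ be a cubic hypersurface with $n\ge10$. Then
\[
N(X,B)\gg_X B^{n-9}\qquad\text{as }B\to\infty,
\]
unless $n=10$ and $X$ is a cone over a cubic in $\Pb^8$ with no rational point.
\end{theorem}

In the excluded case $X(\Qb)$ is a single point. The exception disappears if one counts integer vectors.

\begin{corollary}\label{cor:integer}
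Every cubic form over $\Qb$ in $n\geq 10$ variables has $\gg B^{n-9}$ integer zeros $x$ with $|x|\le B$. The exponent is best possible for every $n$.
\end{corollary}

\begin{remark}
The circle method enters only through the existence of one rational point. We need \cite{BBGW} only for forms with $10$ to $13$ essential variables, since \cite{HB07} covers the rest.
\end{remark}

The same question makes sense for systems of forms of any odd degree. Schmidt \cite{Schmidt} proved that $r$ forms of odd degrees at most $d$ in $n$ variables have $\gg B^{n-c}$ integer zeros with $|x|\le B$, where $c$ depends only on $d$ and $r$. His regularization process gives a value of $c$ of highly recursive type. Lampert, Snowden and Ziegler \cite{LSZ} proved that the Zariski closure of the rational zeros has codimension polynomial in $r$, but did not count them. We obtain a polynomial value of $c$, in the following stronger form.

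\begin{theorem}[Polynomial bounds in Schmidt's theorem]\label{thm:odd}
For every $d$ there are constants $a,b$ with the following property. Let $f_1,\dots,f_r\in\Qb[x_1,\dots,x_n]$ be forms of odd degrees at most $d$.
\begin{enumerate}[label=(\alph*)]
\item\label{i:complete} There are a subspace $W\subseteq\Qb^n$ of dimension at most $ar^b$ and an integer $M\ge1$ such that, for every $z\in M\Zb^n$, the coset $z+W$ contains an integer common zero $x$ with $|x|\ll|z|$.
\item\label{i:count} The forms have $\gg B^{n-ar^b}$ integer common zeros with $|x|\le B$.
\end{enumerate}
\end{theorem}

\noindent The implied constants and $M$ depend on the forms. The constants $a,b$ involve those of \cite{LSZ}, and we do not make them explicit.

\medskip
We outline the proof of Theorem~\ref{thm:cubic}. The tangent hyperplane section at a rational point has an equation $x_0Q(z)+F(z)=0$, and is parametrized by $z\mapsto(-F(z):Q(z)z)$. This triples the logarithmic height, so by itself it yields only about $B^{n/3}$ points. The height drops when $Q(z)$ and $F(z)$ share a large factor, that is, when $z$ lies on the polar cone $Q=F=0$ to a large modulus. Modulo $p^2$, the smooth points of the polar cone are covered by lattices, which have vectors of length only slightly more than $p$. Summing over these lattices and over $p$ gives enough points, provided that $Q$ has nearly full rank. When it does not, the tangent section is linear in many variables and we solve for those instead.

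Covering the solutions of a congruence by lattices is familiar from upper-bound arguments such as \cite{HB97}; here it is used for a lower bound. For polar cones we follow the terminology of \cite{GGW}. Theorem~\ref{thm:odd} rests on the towers of \cite{LSZ} and on a version of Sylvester's obliteration \cite{Sylvester,GGW} that keeps track of the size of the solution.

\section{Preliminaries}

\subsection{Notation}
We write $|\cdot|$ for the sup norm and $\Vb(f_1,\dots,f_r)$ for a common zero locus. Implied constants may depend on the forms under consideration and on the small parameters $\varepsilon,\delta,\eta$, unless we say otherwise. A rational change of coordinates alters heights by a bounded factor, so we make such changes freely.

\subsection{Counting}
A rational linear subspace of $\Pb^{n-1}$ of projective dimension $m-1\ge1$ has $\gg B^m$ points of height at most $B$. If $X$ is a cone over $X_0$, obtained by adjoining $m\geq0$ variables that do not occur in the equation, then
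\begin{equation}\label{eq:cone}
N(X,B)\gg B^m N(X_0,B).
\end{equation}
We also use the standard fact that a $k$-dimensional affine variety has $O(U^k)$ integer points with $|x|\le U$. The same bound holds for integer vectors reducing to a point of such a variety over $\Fb_p$, when $1\le U<p/2$. The implied constant depends only on the number of variables and the degrees of the equations.

\begin{theorem}\label{thm:upper}\mbox{}
\begin{enumerate}[label=(\alph*)]
\item\label{i:dg} \textup{(Salberger \cite{Salberger})} If $Z\subset\Pb^m_\Qb$ has pure dimension $k$ and no geometric component of $Z$ is linear, then $N(Z,B)\ll B^{k+\varepsilon}$.
\item\label{i:quad} \textup{(Heath-Brown \cite{HB02})} A quadratic form of rank at least $3$ in $m$ variables has $O_{m,\varepsilon}(U^{m-2+\varepsilon})$ integer zeros with $|u|\le U$, uniformly in its coefficients.
\item\label{i:sieve} \textup{(Ekedahl \cite{Ekedahl})} Suppose that finitely many integer polynomials have a common zero locus of codimension at least $2$. Then the upper density of the integer vectors at which their values have greatest common divisor exceeding $M$ tends to $0$ as $M\to\infty$.
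\end{enumerate}
\end{theorem}

\subsection{Cubic hypersurfaces}

\begin{theorem}\label{thm:known}
Let $X\subset\Pb^{n-1}_\Qb$ be a cubic hypersurface.
\begin{enumerate}[label=(\alph*)]
\item\label{i:exist} \textup{(\cite{BBGW})} If $n\ge10$, then $X(\Qb)\ne\emptyset$.
\item\label{i:kollar} \textup{(Koll\'ar \cite{Kollar})} If $n\ge4$ and $X$ is irreducible, is not a cone, and has a rational point, then $X$ is unirational over $\Qb$. In particular, $X(\Qb)$ is Zariski dense.
\item\label{i:descent} \textup{(Kazhdan--Polishchuk \cite{KP})} If $X$ contains a linear subspace of codimension $c$ in $\Pb^{n-1}$ over $\Qbar$, then it contains one of codimension at most $3c$ over $\Qb$.
\end{enumerate}
\end{theorem}

\section{Geometric constructions}\label{s:geom}

\subsection{General tangent sections}
We first put the tangent hyperplane section at a general point into a normal form.

\begin{definition}\label{def:adm}
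A cubic form with integer coefficients
\begin{equation}\label{eq:G}
G=\sum_{j=0}^{k-1}x_jq_j(u)+f(u),\qquad u=(u_1,\dots,u_\rho),
\end{equation}
is \emph{admissible of type $(k,\rho)$} if the quadratic forms $q_0,\dots,q_{k-1}$ are linearly independent, $q_0$ has rank $\rho\ge3$, and $G$ vanishes on no linear subspace of codimension $2$ over $\Qbar$.
\end{definition}

\begin{prop}\label{prop:section}
Let $X\subset\Pb^{n-1}_\Qb$ be a cubic hypersurface with dense rational points which contains no linear subspace of codimension $3$ over $\Qbar$. Then some rational hyperplane section of $X$ is a cone over $\Vb(G)$, where $G$ is admissible of some type $(k,\rho)$ and the number of adjoined variables is $n-1-k-\rho\geq 0$.
\end{prop}

\begin{proof}
The hypothesis implies that $X$ is geometrically irreducible. Let $\xi\in X(\Qb)$ be general. In coordinates with $\xi=(1:0:\dots:0)$, the tangent hyperplane section has equation $x_0Q(z)+F(z)=0$ with $z\in\Ab^{n-2}$, and $Q$ is the second fundamental form at $\xi$. Let $\rho$ be its rank, and write $z=(x_1,\dots,x_v,u)$ so that $Q=q_0(u)$ with $u\in\Ab^\rho$.

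In characteristic zero, the closure of the fiber of the Gauss map through a general point is linear, and its tangent space is the kernel of the second fundamental form \cite[\S2]{GH}. Here it is the subspace $u=0$ of the tangent hyperplane, which has codimension $\rho+1$ in $\Pb^{n-1}$. Hence $\rho\ge3$.

The hyperplane is tangent to $X$ along this fiber, so the section is singular along $u=0$. Its equation therefore has the form $\sum_{j=0}^vx_jq_j(u)+f(u)$. After a linear change of the $x_j$ we may assume that $q_0,\dots,q_{k-1}$ are independent and that the other $q_j$ vanish. Finally, a subspace of codimension $2$ in $\Vb(G)$ would give one of codimension $3$ in $X$.
\end{proof}

\subsection{Polar cones}
Let $G$ be admissible. Put $s=k+\rho-1$ and $z=(x_1,\dots,x_{k-1},u)\in\Ab^s$, and write
\begin{equation}\label{eq:QF}
G=x_0Q(z)+F(z),
\end{equation}
so that $Q=q_0$ has rank $\rho$. The \emph{polar cone} of $G$ at $(1:0:\dots:0)$ is cut out by $Q$ and $F$. We regard it as the affine cone $\Vb(Q,F)\subset\Ab^s$, whose non-zero points are the directions of the lines on $\Vb(G)$ through that point. Projection from the point shows that
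\begin{equation}\label{eq:param}
[z]\longmapsto\big(-F(z):Q(z)z\big)
\end{equation}
maps $\{[z]\in\Pb^{s-1}:Q(z)\ne0\}$ injectively to $\Vb(G)$.

\begin{lemma}\label{lem:polar}
The polar cone has pure codimension $2$ in $\Ab^s$, and none of its geometric components lies in a hyperplane.
\end{lemma}

\begin{proof}
Since $\rho\ge3$, the form $Q$ is irreducible over $\Qbar$. If it divided $F$, then $G$ would have a linear factor. This proves the first claim.

Suppose that a component lies in a hyperplane $\ell=0$. The restriction of $Q$ to this hyperplane is non-zero, and the component is a hypersurface in it. So the restrictions of $Q$ and $F$ have a common factor of degree $1$ or $2$. The restriction of $G$ to $\ell=0$ is then reducible and has a linear factor, contrary to admissibility.
\end{proof}

\section{Rational points on cubics via polar cones}\label{s:cubic}

Throughout this section $G$ is admissible of type $(k,\rho)$ and $Y=\Vb(G)$. We show that $N(Y,B)\gg B^{k+\rho-8}$, treating $k\le10$ and $k\ge11$ separately.

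\subsection{Lattices on the polar cone}

\begin{prop}\label{prop:small_k}
If $k\le10$ and $k+\rho\ge9$, then $N(Y,B)\gg B^{k+\rho-8}$.
\end{prop}

\begin{proof}
Use the notation \eqref{eq:QF}. We have $s\ge8$ and $\rho\ge s-9$, and the goal is $N(Y,B)\gg B^{s-7}$. Since $\rho\ge3$ and $\rho>s-10$, we can fix $\eta$ with
\begin{equation}\label{eq:eta}
2/\rho<\eta<1,\qquad \eta(2s-20)<4.
\end{equation}
Let $\delta>0$ be sufficiently small in terms of $s$ and $\eta$. Let $P$ be large, and put $U=P^\eta$ and $Z=P^{1+\eta}$.

Choose a geometric component $\Gamma$ of the polar cone, defined over a number field $K$, and let $\Gamma^\circ$ be its smooth locus. It does not contain the origin, because $\Gamma$ is not linear. Spread $\Gamma^\circ$ out to a smooth scheme over a localization of $\mathcal O_K$ on which $Q$ and $F$ vanish. By Lemma~\ref{lem:polar}, we may assume that each fiber is geometrically irreducible of dimension $s-2$ and lies in no hyperplane.

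For each prime $p\in[P,2P]$ that splits completely in $K$, fix a map $\mathcal O_K\to\Zb_p$. A \emph{pair} will mean $(p,w)$, where $p$ is such a prime and $w\in\Gamma^\circ(\Fb_p)/\Fb_p^\times$. By the theorems of Chebotarev and Lang--Weil,
\begin{equation}\label{eq:pairs}
\#\{\text{pairs}\}\gg P^{s-2}/\log P.
\end{equation}

For each pair choose a lift $\tilde w\in\Gamma^\circ(\Zb_p)$. The tangent space $T$ at $\tilde w$ is a direct summand of $\Zb_p^s$ of rank $s-2$ containing $\tilde w$. Put
\[
\Lambda=\Lambda_{p,w}=\Zb^s\cap\big(\Zb_p\tilde w+pT+p^2\Zb_p^s\big).
\]
This lattice contains $p^2\Zb^s$ and has index $p^{s-3}\cdot p^4=p^{s+1}$. The forms $Q$ and $F$ vanish at $\tilde w$ and their differentials vanish on $T$, so
\begin{equation}\label{eq:divide}
Q(z)\equiv F(z)\equiv0\pmod{p^2}\qquad\text{for all }z\in\Lambda.
\end{equation}
If $z\in\Lambda$ is not divisible by $p$, then its reduction determines $w$, and the primitive vector proportional to $z$ also lies in $\Lambda$. If $z=py\in\Lambda$, then $y$ lies in $T$ modulo $p$.

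\medskip
\noindent\textbf{Short vectors.} Call a pair \emph{good} if $\Lambda$ has no non-zero vector with $|z|<P^{1-\delta}$. We claim that $O(P^{s-2-\delta})$ pairs are not good.

Indeed, such a vector is not divisible by $p$, so we may take it to be primitive, and $(z,p)$ determines the pair. Since $|Q(z)|<p^2$, we have $Q(z)=0$ by \eqref{eq:divide}. By Theorem~\ref{thm:upper}\ref{i:quad}, there are $O(P^{(1-\delta)(s-2)+\varepsilon})$ such $z$. If $F(z)\ne0$, then $z$ arises for $O(1)$ primes $p$, because $p^2\mid F(z)$. If $F(z)=0$, then $z$ lies on the polar cone. By Theorem~\ref{thm:upper}\ref{i:dg} and Lemma~\ref{lem:polar}, there are $O(P^{(1-\delta)(s-3)+\varepsilon})$ of these, and each arises for $O(P)$ primes. The claim follows.

\medskip
\noindent\textbf{Non-isotropic vectors.} Fix a good pair, let $\lambda_1\le\dots\le\lambda_s$ be the successive minima of $\Lambda$, and put $c=\lceil\rho/2\rceil$. Minkowski's second theorem gives
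\[
P^{(1-\delta)(s-c)}\lambda_{s-c+1}^{\,c}\ll P^{s+1},\qquad\text{so}\qquad \lambda_{s-c+1}\ll P^{1+(1+\delta s)/c}.
\]
By \eqref{eq:eta}, this is $o(Z)$ for small $\delta$. A subspace on which $Q$ vanishes has dimension at most $s-c$. Hence $Q$ is non-zero on one of $s-c+1$ independent shortest vectors, or on the sum of two of them. We obtain $z_1\in\Lambda$ with $|z_1|\le Z$ and $Q(z_1)\ne0$.

By the pigeonhole principle, $\Lambda$ contains at least $Z^s/p^{s+1}\gg U^s/P$ vectors $z$ with $|z|\le Z$. For each of them, $Q$ is non-zero on at least one of $z$, $z+z_1$, $z+2z_1$. Summing over good pairs and using \eqref{eq:pairs}, we find
\begin{equation}\label{eq:triples}
\#\{(p,w,z):(p,w)\text{ good},\ z\in\Lambda_{p,w},\ |z|\le3Z,\ Q(z)\ne0\}\gg U^sP^{s-3}/\log P.
\end{equation}

\medskip
\noindent\textbf{Multiples of $p$.} We bound the contribution of $z=py$ to \eqref{eq:triples}. Here $|y|\le3U<p/2$, and $y$ is tangent to $\Gamma^\circ$ at $w$ modulo $p$. The tangent bundle of $\Gamma^\circ$ has dimension $2s-4$, so the fibers of its projection to $\Ab^s$ have dimension at most $s-4$ outside some hypersurface $\Delta$. This remains true modulo all large $p$. For fixed $p$ there are three cases.
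\begin{itemize}
\item There are $O(U^s)$ vectors $y$ outside $\Delta$ modulo $p$. Each arises for $O(P^{s-5})$ classes $w$.
\item There are $O(U^{s-1})$ vectors $y$ in $\Delta$ but outside the radical of $Q$ modulo $p$. Tangency forces $w$ to lie in the hyperplane $\nabla Q(w)\cdot y=0$, so each arises for $O(P^{s-4})$ classes $w$.
\item There are $O(U^{s-\rho})$ vectors $y$ in the radical of $Q$ modulo $p$. Each arises for $O(P^{s-3})$ classes $w$.
\end{itemize}
After summing over $p$, the total is
\[
\ll U^sP^{s-3}\big(P^{-1}+U^{-1}+PU^{-\rho}\big).
\]
Since $\eta\rho>2$, this is negligible. Thus \eqref{eq:triples} still holds when we require $p\nmid z$.

\medskip
\noindent\textbf{The count.} Consider a class $[z]\in\Pb^{s-1}(\Qb)$ arising from one of these triples, and let $z_0$ be a primitive representative. Then $z_0\in\Lambda_{p,w}$. Since $p^2$ divides the non-zero integer $Q(z_0)$, there are $O(1)$ choices for $p$, and then $w$ is determined. Since the pair is good, $|z_0|\ge P^{1-\delta}$, so there are $O(P^{\eta+\delta})$ choices for $z$. The number of distinct classes is therefore
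\[
\gg P^{s-3+(s-1)\eta-\delta}/\log P.
\]
By \eqref{eq:divide}, the image of $[z]$ under \eqref{eq:param} has height $O(Z^3/P^2)=O(P^{1+3\eta})$. Choose $P$ so that this bound equals $B$. The second inequality in \eqref{eq:eta} says exactly that
\[
s-3+(s-1)\eta>(1+3\eta)(s-7).
\]
For small $\delta$ we conclude that $N(Y,B)\gg B^{s-7}$.
\end{proof}

\subsection{Linear fibrations}
For larger $k$ we fix $u$ and solve \eqref{eq:G} for the $x_j$. Write $q=(q_0,\dots,q_{k-1})$. If $t\in\Zb$, then $(x,tu)$ is a zero of $G$ whenever
\begin{equation}\label{eq:linear}
x\cdot q(u)=-tf(u).
\end{equation}

\begin{lemma}\label{lem:fibers}
Let $U\le B$. Suppose that, for $R$ primitive vectors $u$ with $|u|\le U$, equation \eqref{eq:linear} has an integer solution with $t\ne0$, $t\ll1$ and $|x|\ll B$. Then $Y$ has $\gg RB^{k-1}/U^2$ rational points of height $O(B)$.
\end{lemma}

\begin{proof}
Fix one solution for each $u$. As $x'$ runs over the integer points of $[0,B]^k$, the number $x'\cdot q(u)$ takes $O(BU^2)$ values. Taking differences gives $\gg B^{k-1}/U^2$ integer vectors $x'$ with $|x'|\le B$ and $x'\cdot q(u)=0$. Add these to the fixed solution. The resulting projective points are distinct, provided that we use only one of each pair $\pm u$.
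\end{proof}

\begin{lemma}\label{lem:reducible}
Suppose that $k\ge11$. Let $\mcq$ be the span of the $q_j$, and let $\Sigma\subset\mcq_{\Qbar}$ be the locus of forms of rank at most $2$. Then either $\Sigma$ has codimension at least $2$, or $\mcq$ has a rational hyperplane whose members share a rational linear factor.
\end{lemma}

\begin{proof}
From $k\le\rho(\rho+1)/2$ we get $\rho\ge5$, so a general member of $\mcq$ is not a sum of two members of $\Sigma$. A general line in $\Pb(\mcq)$ therefore meets $\Pb(\Sigma)$ in at most one point. Thus, if $\Sigma$ has components of codimension $1$, there is only one, and it is a hyperplane. By uniqueness it is defined over $\Qb$.

By Bertini's theorem, a linear system of reducible quadrics either has a fixed component or consists of forms in two linear forms. In the second case it has dimension at most $3$ as a vector space. So the members of the hyperplane share a linear factor. This factor is unique up to scaling, and hence rational.
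\end{proof}

\begin{prop}\label{prop:large_k}
If $k\ge11$, then $N(Y,B)\gg B^{k+\rho-4}$.
\end{prop}

\begin{proof}
We treat the two cases of Lemma~\ref{lem:reducible}.

\medskip
\noindent\textbf{A common factor.} After changing coordinates we may assume that $q_1=u_1u_2$ and $q_2=u_1u_3$, and that $q_0$ still has rank $\rho$. The restriction of $q_0$ to $u_1=0$ is non-zero. Hence there are $\gg B^{\rho-1}$ integer vectors $u$ with $|u|\le B$ and
\[
u_1=1,\qquad\gcd(u_2,u_3)=1,\qquad|u_2|\gg B,\qquad|q_0(u)|\gg B^2.
\]
For each of them, choose an integer $x_0\ll B$ with $x_0q_0(u)+f(u)\ll B^2$. Then choose integers $x_1,x_2\ll B$ with $x_1u_2+x_2u_3=-x_0q_0(u)-f(u)$. This solves \eqref{eq:linear} with $t=1$. Lemma~\ref{lem:fibers}, with $U=B$, gives the result.

\medskip
\noindent\textbf{Few reducible members.} Suppose that $\Sigma$ has codimension at least $2$. Change the basis of $\mcq$ so that the span of $q'=(q_0,q_1,q_2,q_3)$ meets $\Sigma$ in dimension at most $2$. This span contains an irreducible quadric, so $\Vb(q')$ has codimension at least $2$. By Theorem~\ref{thm:upper}\ref{i:sieve}, a positive proportion of the $u\in\Zb^\rho$ with $|u|\le U$ are primitive and satisfy
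\[
|q'(u)|\gg U^2,\qquad t(u):=\gcd q'(u)\ll1.
\]
For these $u$, the lattice $L_u=\{y\in\Zb^4:y\cdot q'(u)=0\}$ has rank $3$ and determinant $O(U^2)$.

Put $A=U^{1/2-\delta}$ with $\delta>0$ small. Of the non-zero $y\in\Zb^4$ with $|y|\le A$, only $O(A^2)$ have $y\cdot q'\in\Sigma$. By Theorem~\ref{thm:upper}\ref{i:quad}, the number of $u$ for which $L_u$ has a non-zero vector of norm at most $A$ is
\[
\ll A^4U^{\rho-2+\varepsilon}+A^2U^{\rho-1}=o(U^\rho).
\]
For the remaining $\gg U^\rho$ vectors $u$, Minkowski's second theorem bounds the last minimum of $L_u$ by $O(U^2/A^2)=O(U^{1+2\delta})$.

The integer solutions of $y\cdot q'(u)=-t(u)f(u)$ form a coset of $L_u$ in an affine hyperplane at distance $O(U)$ from the origin. So there is one with $|y|\ll U^{1+2\delta}$. Take $B=U^{1+2\delta}$. Lemma~\ref{lem:fibers} gives $\gg B^{k-1}U^{\rho-2}$ points, which exceeds $B^{k+\rho-4}$ when $\delta$ is small.
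\end{proof}

\subsection{Proof of Wooley's conjecture}

\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
Suppose first that $X$ is not a cone. If it contains a rational hyperplane, we are done. Otherwise it is irreducible, and it is geometrically irreducible because a union of three conjugate hyperplanes is a cone. By Theorem~\ref{thm:known}\ref{i:exist} and~\ref{i:kollar}, $X(\Qb)$ is dense.

Let $n=10$. At a general rational point, the tangent section is $x_0Q(z)+F(z)=0$ with $z\in\Ab^8$ and $Q\ne0$. Applying \eqref{eq:param} to $|z|\ll B^{1/3}$ gives $N(X,B)\gg B^{8/3}$.

Let $n\ge11$. If $X$ contains a linear subspace of codimension $3$ over $\Qbar$, then by Theorem~\ref{thm:known}\ref{i:descent} it contains a rational one of codimension at most $9$. That subspace has $\gg B^{n-9}$ points. Otherwise, let $G$ be as in Proposition~\ref{prop:section} and put $Y=\Vb(G)$. We have
\[
N(Y,B)\gg B^{k+\rho-8}.
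\]
For $k+\rho\le8$ this holds because $(1:0:\dots:0)\in Y$. For $k+\rho\ge9$ it follows from Propositions~\ref{prop:small_k} and~\ref{prop:large_k}. By \eqref{eq:cone},
\[
N(X,B)\gg B^{n-1-k-\rho}\cdot B^{k+\rho-8}=B^{n-9}.
\]

Finally, suppose that $X$ is a cone, and let $X_0$ be defined by the same form in its $n_0<n$ essential variables. If $n_0\ge10$, apply the result just proved to $X_0$ and use \eqref{eq:cone}. If $n_0\le9$ and $n-n_0\ge2$, the vertex has $\gg B^{n-n_0}\ge B^{n-9}$ points. The remaining case is $n=10$ and $n_0=9$. There \eqref{eq:cone} gives $N(X,B)\gg B$ unless $X_0(\Qb)=\emptyset$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:integer}]
In the exceptional case of Theorem~\ref{thm:cubic}, the multiples of the vertex give $\gg B$ integer zeros. An anisotropic cubic form in nine variables, regarded as a form in $n$ variables, shows that the exponent is sharp.
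\end{proof}

\section{Integer points on intersections of odd degree}\label{s:odd}

\subsection{Obliteration with heights}
We construct forms which can cancel any terms of lower degree, using integers of the natural size.

\begin{definition}
A tuple of integer forms $\Phi=(\Phi_1,\dots,\Phi_N)$ of degrees $e_1,\dots,e_N\ge1$ is \emph{absorbing} if for every $C$ there is a $C'$ with the following property. Let $H\ge1$ be an integer, and let $g_i$ be integer polynomials with $\deg g_i<e_i$ whose coefficients in degree $j$ have absolute value at most $CH^{e_i-j}$. Then the system $\Phi_i+g_i=0$, $1\le i\le N$, has an integer solution of norm at most $C'H$.
\end{definition}

\begin{lemma}[Obliteration over $\Zb$]\label{lem:absorb}
For all $e_1,\dots,e_N\in[1,d]$ there is an absorbing tuple of these degrees in at most $D_d(N)$ variables, where $D_d$ is a polynomial depending only on $d$.
\end{lemma}

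\begin{proof}
We induct on $d$. Take variables $y=(y_{i,l})$, indexed by $1\le i\le N$ and $0\le l<e_i$. Consider the pairs $(i,\alpha)$, where $y^\alpha$ is a monomial with $1\le|\alpha|<e_i$. There are at most $N(dN+1)^d$ of them, and none if $d=1$. Let $(\Phi'_{i,\alpha})$ be an absorbing tuple of degrees $e_i-|\alpha|\le d-1$ in new variables $v$. Define
\[
\Phi_i=y_{i,0}\quad\text{if }e_i=1,\qquad\qquad
\Phi_i=\sum_{1\le|\alpha|<e_i}y^\alpha\Phi'_{i,\alpha}(v)\quad\text{if }e_i\ge2.
\]
The number of variables is polynomial in $N$.

Let the $g_i$ be given. For $1\le|\alpha|<e_i$, the coefficient of $y^\alpha$ in $\Phi_i+g_i$ is $\Phi'_{i,\alpha}(v)$ plus a polynomial in $v$ of lower degree, whose coefficients in degree $j$ are $O(H^{e_i-|\alpha|-j})$. We require the coefficient of $y_{i,l}$ to equal $H^l$, and the other coefficients in this range to vanish. Since $l\le e_i-1$, the inductive hypothesis provides an integer vector $v\ll H$ meeting all of these requirements. For this $v$ and every $i$,
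\[
\Phi_i+g_i=\sum_{l=0}^{e_i-1}H^ly_{i,l}+g_i(0,v),\qquad g_i(0,v)\ll H^{e_i}.
\]
Expanding $-g_i(0,v)$ in base $H$ gives a solution with all $y_{i,l}\ll H$.
\end{proof}

\subsection{Towers}
A \emph{tower} is a sequence $\mcf=(\mcf_1,\dots,\mcf_d)$, where $\mcf_e$ is a list of $s_e\geq0$ forms of degree $e$ over $\Qb$. It is \emph{odd} if $s_e=0$ for all even $e$. It is \emph{$(C,D)$-strong} if the following holds over $\Qbar$ for every $e$: no non-trivial linear combination of $\mcf_e$ is congruent, modulo the ideal generated by $\mcf_1,\dots,\mcf_{e-1}$, to a sum of at most $C(s_e+\dots+s_d+1)^D$ products of two forms of positive degree.

\begin{theorem}[{\cite[Theorems 1.4 and 1.5, Proposition 2.4, Lemma 3.5]{LSZ}}]\label{thm:LSZ}\mbox{}
\begin{enumerate}[label=(\alph*)]
\item\label{i:dense} There are $C_0,D_0$, depending only on $d$, such that the zero locus of an odd $(C_0,D_0)$-strong tower is irreducible of codimension $\sum s_e$ and has dense rational points.
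\item\label{i:reg} Given $d,C,D$, there are $a_0,b_0$ such that any $r$ rational forms of odd degrees at most $d$ lie in the ideal of an odd $(C,D)$-strong tower with $\sum s_e\le a_0r^{b_0}$.
\end{enumerate}
\end{theorem}

Let $\mcf$ be an odd tower with integer coefficients. For $e=d,d-1,\dots,1$ we define a block of variables $t_e$ and forms $\Psi_f$ for $f\in\mcf_e$. Write $t_{>e}=(t_{e+1},\dots,t_d)$. By Lemma~\ref{lem:absorb}, choose an absorbing tuple $(\Phi_{f,\alpha}(t_e))$ of degrees $e-|\alpha|$, indexed by the $f\in\mcf_e$ and the monomials $t_{>e}^\alpha$ with $0\le|\alpha|<e$. Put
\[
\Psi_f=\sum_{|\alpha|<e}t_{>e}^\alpha\,\Phi_{f,\alpha}(t_e).
\]
Let $m_e$ be the number of variables in $t_e$, with $m_e=0$ if $s_e=0$. Downward induction on $e$ gives constants $a_1,b_1$, depending only on $d$, such that
\begin{equation}\label{eq:blocks}
m_e+\dots+m_d\le a_1(s_e+\dots+s_d+1)^{b_1}.
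\end{equation}

\begin{prop}\label{prop:frames}
There are $C,D$ depending only on $d$ such that, if $\mcf$ is $(C,D)$-strong, then there are integer $n\times m_e$ matrices $A_e$ and an integer $\lambda\ge1$ with
\begin{equation}\label{eq:frames}
f(A_et_e+\dots+A_dt_d)=\lambda^e\Psi_f\qquad\text{for all }e\text{ and all }f\in\mcf_e.
\end{equation}
\end{prop}

\begin{proof}
Regard $\lambda$ and the entries of the $A_e$ as unknowns. Comparing coefficients in \eqref{eq:frames} gives an odd tower $\mcf'$ in these unknowns. By \eqref{eq:blocks}, the number of its forms of degree at least $e$ is bounded by a polynomial in $s_e+\dots+s_d$ that depends only on $d$.

We check that $\mcf'$ is strong as in \cite[Lemma 3.11]{LSZ}. Take a non-trivial linear combination of $\mcf'_e$. Set $\lambda=0$, and replace the $i$th column of $(A_1|\cdots|A_d)$ by $\mu_ix$, where $x\in\Ab^n$ is variable and the $\mu_i$ are general scalars. Each form of $\mcf'$ becomes a scalar multiple of the form of $\mcf$ from which it came, and our combination becomes a non-trivial combination of $\mcf_e$. So a short decomposition for $\mcf'$ gives one for $\mcf$. For suitable $C$ and $D$, it follows that $\mcf'$ is $(C_0,D_0)$-strong. The same argument applies after adjoining $\lambda$ to $\mcf'_1$.

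By Theorem~\ref{thm:LSZ}\ref{i:dense}, the zero locus of $\mcf'$ has dense rational points, and adjoining $\lambda$ raises its codimension. Hence it has a rational point with $\lambda\ne0$. The equations are homogeneous, so we may scale this point to have integer coordinates and $\lambda\geq1$.
\end{proof}

We can now prove our second main result.

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Take $C,D$ as in Proposition~\ref{prop:frames}. By Theorem~\ref{thm:LSZ}\ref{i:reg}, it suffices to find zeros of an odd $(C,D)$-strong tower $\mcf$ whose size is polynomial in $r$. We may assume that its coefficients are integers. Let $A_e$ and $\lambda$ be as in \eqref{eq:frames}. Let $W_{>e}$ be the span of the columns of $A_{e+1},\dots,A_d$, and put $W=W_{>0}$ and $M=\lambda^{d^2}$. By \eqref{eq:blocks}, $\dim W\le ar^b$ for constants $a,b$ depending only on $d$.

Let $z\in M\Zb^n$ be non-zero, and put $H=|z|$. Starting from $y_0=z$, we construct vectors
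\[
y_e=y_{e-1}+A_e\tau_e\in\lambda^{d(d-e)}\Zb^n,\qquad|y_e|\ll H,
\]
such that $\mcf_e$ vanishes on $y_e+W_{>e}$.

Suppose that $y_{e-1}$ has been found, and write $y_{e-1}=\nu\lambda^dy$ with $\nu=\lambda^{d(d-e)}$ and $y\in\Zb^n$. By \eqref{eq:frames}, for $f\in\mcf_e$ we have
\[
f\Big(\lambda^dy+\sum_{j\ge e}A_jt_j\Big)=\lambda^e\sum_{|\alpha|<e}t_{>e}^\alpha\big(\Phi_{f,\alpha}(t_e)+g_{f,\alpha}(t_e)\big).
\]
Here $\deg g_{f,\alpha}<e-|\alpha|$. The coefficients of $g_{f,\alpha}$ in degree $j$ are forms of positive degree $e-|\alpha|-j$ in $\lambda^dy$, with integer coefficients, divided by $\lambda^e$. They are therefore integers of size $O(H^{e-|\alpha|-j})$. Since the tuple $(\Phi_{f,\alpha})$ is absorbing, there is an integer vector $t_e\ll H$ at which all of the brackets vanish. By homogeneity, $\tau_e=\nu t_e$ has the required properties.

The vector $x=y_d$ lies in $y_e+W_{>e}$ for every $e$, so it is a zero of $\mcf$. It lies in $z+W$ and satisfies $|x|\ll|z|$, which proves \ref{i:complete}. For a small constant $c>0$, the vectors $z\in M\Zb^n$ with $|z|\le cB$ represent $\gg B^{n-\dim W}$ cosets of $W$. Each coset contains a zero with $|x|\le B$, which proves \ref{i:count}.
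\end{proof}

\end{document}
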